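\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Cables of slice genus at most one]{Knots of large slice genus whose cables\\ have slice genus at most one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct knots of arbitrarily large slice genus whose $(2,1)$-cables bound smooth punctured tori in the four-ball. It follows that no satellite operator of even winding number is a quasi-isometric embedding of the concordance group. For these operators we also determine, up to bounded error, all possible values of the slice genera of a knot and its satellite.
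\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a pattern of winding number $w$, and let $P(K)$ be its satellite with companion $K\subset S^3$. By a theorem of Schubert \cite{Sch}, the Seifert genera of these knots satisfy
$$
g(P(K))\geq |w|\,g(K).
$$
It is natural to ask whether anything similar holds for the smooth slice genus $g_4$ or the topological slice genus $\gt$. When $g_4(K)=|\tau(K)|$, the inequality holds for $g_4$ up to an additive constant, because cabling multiplies $\tau$ by the winding number up to bounded error \cite{Ho}. For $\gt$ the factor $|w|$ must be given up: Feller, Miller and Pinz\'on-Caicedo \cite{FMP} and McCoy \cite{Mc} showed that the $(w,1)$-cable satisfies $\gt(K_{w,1})\leq g(K)$.

Cochran and Harvey \cite{CH} studied satellite operators as maps of the concordance group with the metric $d(K,J)=g_4(K\#-J)$. They proved that $P$ is bounded if $w=0$, and is a quasi-isometry if $w=\pm1$. For $|w|\geq2$, their work leaves open whether $P$ is a quasi-isometric embedding, and even whether a bound on $g_4(P(K))$ gives any bound at all on $g_4(K)$. This is a coarse form of Miyazaki's question \cite{My} whether a knot with a slice cable must be slice.

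We show that there is no such bound.

\begin{theorem}\label{main}
For every $n$ there is a knot $K\subset S^3$ with
$$
\gt(K)\geq n \qquad\text{and}\qquad g_4(K_{2,1})\leq 1.
$$
\end{theorem}

Since $\gt\leq g_4$, the theorem applies in both categories. Patterns with equal winding numbers give operators at bounded distance from each other, so we obtain

\begin{cor}\label{even}
There is a sequence of knots $K_n$ with $\gt(K_n)\to\infty$ such that $g_4(P(K_n))$ is bounded for every pattern $P$ of even winding number. In particular, no such pattern induces a quasi-isometric embedding of the smooth or the topological concordance group.
\end{cor}

In fact, for even $w$ the elementary upper bound $g_4(P(K))\leq |w|g_4(K)+C$ is, up to bounded error, the only relation between the two slice genera (Theorem~\ref{cone}). Our method does not apply to odd winding numbers. It also does not produce slice cables, so Miyazaki's question itself is not answered here.

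The knots in Theorem~\ref{main} come from a twisted interval bundle embedded in the standard four-ball. Twisted interval bundles were used by Kawauchi \cite{Ka} to slice strongly negative amphichiral knots in rational homology balls. Our lower bound follows the strategy with which Miller \cite{Mi} found amphichiral knots of large slice genus: we infect along pairs of curves by a knot and its mirror image, and detect the result with Casson--Gordon signatures.

\section{Casson--Gordon Signatures and Satellites}

We first state the results of Gilmer, Litherland, and Cochran and Harvey on which we rely.

Let $\Sigma(K)$ be the double branched cover of $K$. We write $\sigma_K(\zeta)$ for the Levine--Tristram signature, with $\sigma_K(1)=0$, and put $\sigma(K)=\sigma_K(-1)$. For a character $\chi\colon H_1(\Sigma(K))\to\Q/\Z$ of prime power order, let $\sigma(K,\chi)\in\Q$ be the Casson--Gordon signature usually denoted $\sigma_1\tau(K,\chi)$; see \cite{CG,Gi}.

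\begin{prop}[{\cite[Theorem 1]{Gi}}]\label{gilmer}
Suppose that $K$ bounds a locally flat oriented surface of genus $g$ in $B^4$. Then the linking form on $H^1(\Sigma(K);\Q/\Z)$ is an orthogonal sum $\beta_1\oplus\beta_2$, where $\beta_1$ has an even presentation of rank $2g$, and $\beta_2$ has a metabolizer whose nontrivial elements $\chi$ of prime power order all satisfy
\begin{equation}\label{cg}
|\sigma(K,\chi)+\sigma(K)|\leq 4g.
\end{equation}
\end{prop}

(For the locally flat formulation, see also \cite{Mi}.) If $\dim H_1(\Sigma(K);\Z/3)>2g$, then the group of $\beta_2$ has order divisible by $3$, and so does the metabolizer. In this case (\ref{cg}) holds for some $\chi$ of order $3$.

Let $\eta$ be an unknot disjoint from $K$. To \emph{infect} $K$ along $\eta$ by a knot $J$, one replaces a neighborhood of $\eta$ by the exterior of $J$, interchanging meridians and longitudes. The resulting manifold is again $S^3$. If $\eta$ lies in a three-ball, the operation turns this ball into a three-ball.

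\begin{prop}[\cite{Li}]\label{lith}
Let $\eta_1,\dots,\eta_r$ form an unlink in $S^3$, disjoint from $K$, with $\lk(\eta_i,K)=0$. Let $K'$ be obtained by infecting $K$ along each $\eta_i$ by $J_i$. Then $\sigma(K')=\sigma(K)$, and there is a canonical isomorphism $H_1(\Sigma(K'))\cong H_1(\Sigma(K))$ under which, for every nontrivial character $\chi$ with values in $\Z/3$,
$$
\sigma(K',\chi)=\sigma(K,\chi)+2\sum_i\sigma_{J_i}\big(\omega^{\chi(\widehat\eta_i)}\big).
$$
Here $\omega=e^{2\pi\sqrt{-1}/3}$, and $\widehat\eta_i$ is either lift of $\eta_i$ to $\Sigma(K)$.
\end{prop}

A nontrivial $\chi\colon H_1(\Sigma(K))\to\Z/3$ corresponds to a surjection
$$
\rho\colon\pi_1(S^3\setminus K)\to S_3 .
$$
Loops having odd linking number with $K$ map to transpositions. A loop $\eta$ with even linking number has $\rho(\eta)=1$ exactly when $\chi(\widehat\eta)=0$.

Finally, we record two coarse properties of satellite operators.

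\begin{prop}[\cite{CH}]\label{coarse}
Let $P$ and $P'$ be patterns with the same winding number. There is a constant $C$ such that, for all knots $K$ and $J$,

{\rm1)} $d(P(K),P'(K))\leq C$;

{\rm2)} $d(P(K\#J),P(K)\#P(J))\leq C$.
\end{prop}

Joining $w>0$ parallel copies of a slice surface by $w-1$ bands also gives
\begin{equation}\label{upper}
g_4(K_{w,1})\leq w\,g_4(K).
\end{equation}

\section{Flags and Cables}

We now define a family of knots $K(T)$. We show that all their $(2,1)$-cables have slice genus at most one, and then find members of the family with large slice genus.

Let $Y$ be the manifold of flags $(\ell_1,\ell_2,\ell_3)$ of mutually perpendicular lines in $\R^3$. It is the quotient of $SO(3)$ by a group of order four, hence a rational homology sphere. Each projection $p_i\colon Y\to\RP^2$, sending a flag to $\ell_i$, is a circle bundle. The associated disk bundle $E_i$ is a rational homology ball with boundary $Y$. Distinct fibers of $p_i$ bound disjoint disks in $E_i$, so they have linking number zero. We always frame a fiber by nearby fibers.

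There is a classical decomposition \cite{Ma}
$$
S^4=E_1\cup (Y\times[0,1])\cup E_3 .
$$
To see it, regard $S^4$ as the unit sphere in the space of traceless real symmetric $3\times3$ matrices, and assign to a matrix with distinct eigenvalues its ordered flag of eigenlines.

Fix $o\in\RP^2$ and a round disk $\Delta$ centered at $o$. Let $B$ be the part of $E_3$ over $\Delta$, and $W$ the part over the complementary M\"obius band. After smoothing corners, $B$ is a four-ball, so its complement
$$
B^4=E_1\cup(Y\times[0,1])\cup W
$$
is a standard four-ball too. Its boundary is the union of two solid tori,
$$
S^3=V\cup\wt N,\qquad V=p_3^{-1}(\Delta),\qquad \wt N=E_3|_{\partial\Delta}.
$$

For $x\in\RP^2$, let $x^*$ be the projective line consisting of the lines perpendicular to $x$. The core of the M\"obius band is $o^*$; put $N=E_3|_{o^*}$. The bundle $p_3$ is the projectivized tangent bundle of $\RP^2$, so the round metric defines parallel transport in $E_3$. The projective lines through $o$ cut the M\"obius band into segments, each meeting $o^*$ once. Transport along these segments makes $W$ an interval bundle
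$$
\pi\colon W\to N .
$$
The endpoints of the intervals form the double cover $\wt N\to N$. Its covering involution extends to $W$ by reflecting each interval, and therefore \emph{reverses} the orientation of $\wt N$.

Choose $a\in o^*$, and consider the disjoint circles
$$
k_1=p_1^{-1}(a),\qquad k_2=p_2^{-1}(a)
$$
in $Y=\partial E_3$. They are the normal and tangent line fields along the geodesic $a^*$, which passes through $o$. In particular, both are parallel sections of $p_3$ over $a^*$. Thus the part of $k_i$ outside $V$ is a fiber $\pi^{-1}(x_i)$, with $x_i\in\partial N$. If we trivialize $V=\Delta\times S^1$ by radial transport, the arcs $k_1\cap V$ and $k_2\cap V$ are diameters of two different meridian disks.

Let $T\subset N$ be any properly embedded arc from $x_1$ to $x_2$, and let $\wt T\subset\wt N$ be its preimage, a pair of arcs. We define
$$
K(T)=(k_1\cap V)\cup(k_2\cap V)\cup\wt T\subset S^3 .
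$$
This is the band sum of $k_1$ and $k_2$ along the band $\pi^{-1}(T)\subset W$, so it is a knot.

\medskip
\noindent{\bf Example.} The points $x_1,x_2$ are antipodal on the boundary of one disk fiber of $N$. Let $T_0$ be the diameter joining them. Then $K(T_0)$ is the boundary of a product of two diameters in $B=\Delta\times D^2$, and is unknotted.

\begin{prop}\label{torus}
For a suitable orientation of $S^4$, and every arc $T$, the $(2,1)$-cable of $K(T)$ bounds a smooth oriented surface of genus one in $B^4$.
\end{prop}

\begin{proof}
Write $K=K(T)$. The manifold $X=(Y\times[0,1])\cup W$ is a rational homology cobordism from $Y=\partial E_1$ to $S^3$. It contains the pair of pants
$$
F=\big((k_1\cup k_2)\times[0,1]\big)\cup\pi^{-1}(T),
$$
a cobordism from $k_1\cup k_2$ to $K$. Orient $k_1$ and $k_2$ so that this cobordism is oriented. We shall find a surface in $E_1$ bounded by cables of $k_1$ and $k_2$, and extend it by a double cover of $F$.

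Let $v$ be a unit vector spanning $a$, and fix a small $t>0$. As $u$ runs over the unit vectors perpendicular to $v$, the flags with
$$
\ell_1=[\,u\cos t-v\sin t\,],\qquad \ell_2=[\,u\sin t+v\cos t\,]
$$
trace out an embedded circle $c\subset Y$. The projection $p_2$ maps $c$ diffeomorphically onto the circle of radius $t$ about $a$. As $t\to0$, the curve $c$ converges to a double cover of $k_2$. Hence $c$ is the $(2,\pm1)$-cable of $k_2$ with respect to the fiber framing. The sign depends only on the orientation of $S^4$, which we choose so that it is $+$. We orient $c$ as a cable of $k_2$.

The projection $p_1$ maps $c$ diffeomorphically onto the boundary of the disk $\Omega$ of radius $\pi/2-t$ about $a$. Consider the four-ball $B_1=E_1|_\Omega\cong\Omega\times D^2$. In its boundary, $k_1$ is the circle $\{a\}\times\partial D^2$, and $c$ is a section over $\partial\Omega$. So $k_1\cup c$ is a Hopf link in $\partial B_1$, and the fiber framing of $k_1$ is its zero framing there. Let $\delta=\pm1$ be the linking number of this Hopf link. Computing linking numbers in $Y$ as intersection numbers in $E_1$, we get
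\begin{equation}\label{delta}
2\lk_Y(k_1,k_2)=\lk_Y(k_1,c)=\delta .
\end{equation}

Let $k'\cup k''$ be the $(2,-2\delta)$-cable of $k_1$, that is, two parallel copies with framing $-\delta$ on the boundary of a thin neighborhood of $k_1$. The exterior of $k_1$ in $\partial B_1$ is a solid torus with core $c$. If $\mu$ is the meridian of $k_1$, then $[c]=\delta\mu$ and $[k']=-\delta\mu$ in the homology of this solid torus. Therefore $c\cup k'$ bounds an oriented annulus in $\partial B_1$ which misses $k''$. Push the annulus slightly into $B_1$. The unknot $k''$ bounds a disk disjoint from it, which runs straight through a collar and closes up further inside $B_1$. We have found an oriented surface
$$
G\subset E_1,\qquad \partial G=c\cup k'\cup k'',
$$
consisting of an annulus and a disk.

Now extend the fiber framings of $k_1$ and $k_2$ to a trivialization $F\times\C$ of the normal bundle of $F$. Since $X$ is a rational homology cobordism, the total linking number of the boundary link with its push-off is the same at the two ends. By (\ref{delta}), the induced framing of $K$ is
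$$
0+0+2\lk_Y(k_1,k_2)=\delta .
$$
Choose a smooth map $f\colon F\to S^1$ of degree $-2\delta$ on $k_1$ and degree $1$ on $k_2$. Its degree on $K$ is $1-2\delta$. The surface
$$
F'=\{(x,z)\in F\times\C: z^2=f(x)\},
$$
placed in a thin tubular neighborhood of $F$, is a connected double cover of $F$. Its boundary in $Y$ is $c\cup k'\cup k''$, up to isotopy. Its boundary in $S^3$ is the $(2,1-2\delta)$-cable of $K$ with respect to the framing $\delta$. With respect to the Seifert framing, this is $K_{2,1}$.

The surface $F'\cup G\subset B^4$ is connected and oriented, has boundary $K_{2,1}$, and has Euler characteristic $-2+1=-1$. So its genus is one.
\end{proof}

For the lower bound, we need to know how the covering involution acts on characters. Put
$$
\Gamma=\pi_1(N\setminus T),\qquad \wt\Gamma=\pi_1(\wt N\setminus\wt T),
$$
so that $\wt\Gamma$ has index two in $\Gamma$. Fix $s\in\Gamma\setminus\wt\Gamma$. The two lifts to $\wt N$ of a loop representing $\gamma\in\wt\Gamma$ represent the conjugacy classes of $\gamma$ and $s\gamma s^{-1}$.

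The two arcs of $K(T)\cap V$ are parallel into $\partial V$ through disjoint half-disks. It follows that $\wt\Gamma\to\pi_1(S^3\setminus K(T))$ is onto. We use this map to regard representations of the knot group as representations of $\wt\Gamma$.

\begin{lemma}\label{curve}
For every surjection $\rho\colon\pi_1(S^3\setminus K(T))\to S_3$, there is $\gamma\in[\wt\Gamma,\wt\Gamma]$ such that exactly one of $\rho(\gamma)$ and $\rho(s\gamma s^{-1})$ is trivial.
\end{lemma}

\begin{proof}
We first show that $s^2$ has odd linking number with $K(T)$. Represent $s$ by an embedded loop in the interior of $N\setminus T$. Its preimage under $\pi$ is a M\"obius band $M\subset W$, disjoint from the pair of pants $F$, and $\partial M$ represents $s^2$. Cap off $M$ by a surface in $B$ to get a closed surface $\widehat M\subset\operatorname{int}E_3$.

Since $s$ goes an odd number of times around $o^*$, the surface $\widehat M$ projects to $\RP^2$ with odd degree, and so generates $H_2(E_3;\Z/2)$. On the other hand, $p_1$ collapses $k_1$ to a point and maps $k_2$ diffeomorphically onto $a^*$. So $k_1+k_2$ generates $H_1(E_1;\Z/2)$. By Alexander duality, $\widehat M$ and $k_1+k_2$ have nonzero mod $2$ linking number in $S^4$. Because $F$ misses $\widehat M$, the same is true of $\widehat M$ and $K(T)$. Computing this number with a Seifert surface for $K(T)$ in $S^3$, we see that $\lk(\partial M,K(T))$ is odd. Thus $\rho(s^2)$ is a transposition.

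The subgroup $[\wt\Gamma,\wt\Gamma]$ is normal in $\Gamma$, and $\rho$ restricts to a surjection $\phi\colon[\wt\Gamma,\wt\Gamma]\to\Z/3$. If the lemma failed, $\phi$ and its conjugate by $s$ would have the same kernel, so they would agree up to an overall sign. Conjugation by $s^2$ would then fix $\phi$. But $\rho(s^2)$ is a transposition, so this conjugation takes $\phi$ to $-\phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition~\ref{torus}, it is enough to find, for $n\geq1$, an arc $T'$ with $\gt(K(T'))\geq n$.

Let $T$ be obtained by tying $n$ local trefoils in $T_0$. Then $R=K(T)$ is the connected sum of $n$ right-handed and $n$ left-handed trefoils, and
$$
\dim H_1(\Sigma(R);\Z/3)=2n .
$$
Apply Lemma~\ref{curve} to each of the finitely many surjections $\pi_1(S^3\setminus R)\to S_3$, and call the resulting elements $\gamma_1,\dots,\gamma_r$. Represent them by disjoint embedded loops $\eta_1,\dots,\eta_r$ in $N\setminus T$. These loops are null-homotopic in $N$, since $\pi_1(N)$ is abelian. They can therefore be turned into an unlink in a three-ball $D\subset\operatorname{int}N$ by crossing changes among themselves. The arcs guiding these changes can be chosen to miss $T$, so the classes in $N\setminus T$ are unaffected. We assume this has been done.

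Fix a large integer $m$, and let $J_i$ be the connected sum of $2^im$ right-handed trefoils. Orient $D$, and infect along each $\eta_i$ by $J_i$. This replaces $D$ by another three-ball. Hence it returns the manifold $N$, unchanged outside $D$, with a new arc $T'$ from $x_1$ to $x_2$.

The ball $D$ has two lifts to $\wt N$. One is oriented as $S^3$, and the other oppositely. Let $\eta_i^+$ and $\eta_i^-$ be the lifts of $\eta_i$ in these two balls. These $2r$ curves form an unlink in $S^3$. Each has linking number zero with $R$, because it represents an element of $[\wt\Gamma,\wt\Gamma]$. The knot $K=K(T')$ is obtained from $R$ by infecting along each $\eta_i^+$ by $J_i$, and along each $\eta_i^-$ by the mirror image of $J_i$.

Let $\chi$ be any character of order $3$, with corresponding representation $\rho$ of the group of $R$. Put $e_i^\pm=0$ if $\rho(\eta_i^\pm)=1$, and $e_i^\pm=1$ otherwise. The right-handed trefoil has signature $-2$ at $\omega^{\pm1}$, and mirroring changes the sign. So Proposition~\ref{lith} gives $\sigma(K)=\sigma(R)=0$ and
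$$
\sigma(K,\chi)=\sigma(R,\chi)-4m\sum_{i=1}^r2^i(e_i^+-e_i^-).
$$
The differences $e_i^+-e_i^-$ lie in $\{0,\pm1\}$, and by the choice of the $\gamma_i$ they are not all zero. The sum is therefore a nonzero integer. The finitely many numbers $\sigma(R,\chi)$ do not depend on $m$. So for $m$ large enough,
$$
|\sigma(K,\chi)+\sigma(K)|>4n
$$
for every $\chi$ of order $3$.

If $K$ bounded a locally flat surface of genus $g<n$, we would have $\dim H_1(\Sigma(K);\Z/3)=2n>2g$. Proposition~\ref{gilmer} would then give a character of order $3$ satisfying (\ref{cg}), which is impossible. Hence $\gt(K)\geq n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{even}]
Take for $K_n$ the knots just constructed. If $P$ has winding number zero, compare it with a small unknot in the solid torus, using Proposition~\ref{coarse}. Otherwise, reversing $P$ if necessary, let its winding number be $2j>0$. The $(j,1)$-cable of the $(2,1)$-cable has the same winding number. By Propositions \ref{coarse} and \ref{torus} and inequality (\ref{upper}),
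\begin{equation}\label{bounded}
g_4\big(P(K(T))\big)\leq j\,g_4\big(K(T)_{2,1}\big)+C\leq j+C
\end{equation}
for every arc $T$. Thus, in either category, $P$ maps an unbounded set to a bounded one.
\end{proof}

\section{An Application: the genera of a knot and its satellite}

Connected sums with torus knots interpolate between the knots of Theorem~\ref{main} and those for which Schubert's inequality holds. This gives all possible pairs of slice genera, up to bounded error.

\begin{theorem}\label{cone}
Let $P$ be a pattern of even winding number $w\neq0$. Then the set of pairs $\big(g_4(K),g_4(P(K))\big)$, as $K$ ranges over all knots, lies at finite Hausdorff distance from the cone
$$
\{(x,y)\in\R^2: 0\leq y\leq |w|x\}.
$$
\end{theorem}

\begin{proof}
We may assume $w>0$. All terms $O(1)$ below depend only on $P$. By (\ref{upper}) and Proposition~\ref{coarse}, we have $g_4(P(K))\leq w\,g_4(K)+O(1)$. So every pair lies within bounded distance of the cone.

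For the converse, let $L_h$ be the positive $(2,2h+1)$ torus knot, $h\geq0$. It has slice genus $h$, and a transverse representative with self-linking number $2h-1$. The $(w,1)$-cable, realized as a closed braid in a thin neighborhood of this representative, has self-linking number
$$
w(2h-1)+(w-1)=2wh-1 .
$$
Rudolph's slice-Bennequin inequality $sl\leq 2g_4-1$ \cite{Ru}, together with (\ref{upper}), shows that the cable has slice genus $wh$. By Proposition~\ref{coarse} and (\ref{bounded}),
\begin{equation}\label{height}
g_4\big(P(K(T)\#L_h)\big)=wh+O(1)
\end{equation}
for all $h$ and all arcs $T$.

Now fix $h$ and vary $T$. The arc $T'$ in the proof of Theorem~\ref{main} was obtained from $T_0$ by modifications inside balls, so it is homotopic to $T_0$ relative to its endpoints. Hence the two arcs are related by isotopies and finitely many crossing changes in $N$. Each crossing change alters $K(T)$ by two crossing changes, and so alters $g_4(K(T)\#L_h)$ by at most $2$. This genus equals $h$ for $T=T_0$, and is at least $n-h$ for $T=T'$.

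Since $n$ is arbitrary, every $x\geq h$ is within distance $1$ of $g_4(K(T)\#L_h)$ for some $T$. By (\ref{height}), every point of the ray $\{(x,wh):x\geq h\}$ is then within distance $O(1)$ of one of our pairs. Every point of the cone is within distance $w$ of such a ray, and the theorem follows.
\end{proof}

\end{document}
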